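\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\G{\Gamma}
\def\D{\Delta}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\germ{\rightsquigarrow}
\def\X{\mathcal{X}}
\def\N{\mathcal{N}}
\def\En{\mathcal{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\PF}{PF}

\title[Superrigidity for $\Out(F_n)$]{Superrigidity for $\Out(F_n)$ in an exponential range}
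\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a free-group analogue of Margulis superrigidity. There is a constant $c>0$ such that, for large $n$ and $m\le 2^{cn}$, every homomorphism from a finite-index subgroup of $\Out(F_n)$ to $\Out(F_m)$ either has finite image or is obtained by lifting to a finite cover of a graph. Nothing is assumed about the kernel or the index. There is a companion theorem for $\Aut(F_n)$.
\end{abstract}

\maketitle

\section{Introduction}

This article is about arbitrary homomorphisms from finite-index subgroups of $\Out(F_n)$ and $\Aut(F_n)$ to $\Out(F_m)$. We shall show that, for $m$ up to an exponential function of $n$, covering spaces account for all of those with infinite image.

The model is the rigidity theory of $\mathrm{SL}(n,\Z)$, $n\ge3$, which has three levels. The Fundamental Theorem of Projective Geometry describes the symmetries of the Tits building. Mostow rigidity describes the isomorphisms between lattices. Margulis superrigidity \cite{Mar} describes all linear representations of a finite-index subgroup: on a further subgroup of finite index, each is algebraic. For free groups, the first level is the theorem of Bestvina and Bridson \cite{BB} on automorphisms of the free factor complex, and the second is commensurator rigidity \cite{FH,HW,BW}. We are concerned with the third.

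The role of algebraic representations is played by the following maps. Let $K<F_n$ be a subgroup of finite index $d$; it is free of rank $d(n-1)+1$. Let $\G$ be a subgroup of $\Out(F_n)$ or $\Aut(F_n)$. We call $\rho:\G\to\Out(K)$ a \emph{covering homomorphism} if the outer class of each $\gamma\in\G$ contains an automorphism that preserves $K$ and whose restriction to $K$ represents $\rho(\gamma)$. If $\G<\Out(F_n)$, such a map is injective, because roots in $F_n$ are unique. Bridson and Vogtmann \cite[Proposition 2.5]{BV12} constructed examples, with $\G$ of finite index in $\Out(F_n)$, for every $d$.

\begin{theorem}\label{thm1}
There are constants $c>0$ and $n_0$ with the following property. Let $n\ge n_0$ and $m\le 2^{cn}$, and let $\G<\Out(F_n)$ be a subgroup of finite index. If $\rho:\G\to\Out(F_m)$ has infinite image, then $F_m$ can be identified with a finite-index subgroup of $F_n$ in such a way that $\rho$ is a covering homomorphism.
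\end{theorem}

In the case of $\Aut(F_n)$ one can also form free products of covers.

\begin{theorem}\label{thm2}
Let $n$ and $m$ be as above, let $\G<\Aut(F_n)$ be a subgroup of finite index, and let $\rho:\G\to\Out(F_m)$ be any homomorphism. Then there is a decomposition $F_m=K_1*\dots*K_q*D$, with $q\ge0$ and each $K_i$ identified with a finite-index subgroup of $F_n$, and there is a subgroup $\G_0<\G$ of finite index such that
\begin{enumerate}
\item $\rho(\G_0)$ preserves the conjugacy class of each $K_i$, and the induced map $\G_0\to\Out(K_i)$ is a covering homomorphism;
\item the induced outer action of $\G_0$ on $F_m/\<\!\<K_1,\dots,K_q\>\!\>\cong D$ is trivial.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $n\ge n_0$ and $1\le m\le 2^{cn}-1$.
\begin{enumerate}
\item A homomorphism from a finite-index subgroup of $\Out(F_n)$ to $\Out(F_m)$ is injective or has finite image. The image can be infinite only if $m=d(n-1)+1$ with $d\ge1$.
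\item Every homomorphism from a finite-index subgroup of $\Out(F_n)$ to $\Aut(F_m)$ has finite image.
\item If $m<n$, every homomorphism from a finite-index subgroup of $\Aut(F_n)$ to $\Aut(F_m)$ or $\Out(F_m)$ has finite image.
\end{enumerate}
\end{corollary}

For large $n$, part (3) answers a question of Bridson and Vogtmann \cite[\S2.2]{BV06}.

A basic difference between $\mathrm{SL}(n,\Z)$ and $\Aut(F_n)$ has to be faced. The quotient of $\mathrm{SL}(n,\Z)$ by a power of an elementary matrix is finite. The quotient of $\Aut(F_n)$ by a large power of a Nielsen transformation is infinite \cite[\S3]{BV06}. So a homomorphism that kills many transvections has no formal reason to have finite image, and the transvections say nothing further about it. We deal with such homomorphisms by means of the following theorem. The \emph{transvection group} associated to a partial basis $J\cup\{e\}$ and an extension of it to a basis consists of the automorphisms that multiply $e$ on the left by an element of $\<J\>$ and fix the other basis elements; its \emph{rank} is $|J|$.

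\begin{theorem}\label{thm3}
There is a constant $k_0$ with the following property. Let $n\ge n_0$ and $m\le2^{cn}$, and let $\G<\Aut(F_n)$ be a subgroup of finite index. If $\eta:\G\to\GL(m,\Z)$ kills a finite-index subgroup of each transvection group of rank $k_0$, then $\eta$ has finite image.
\end{theorem}

The first stage of the proof (Section \ref{s:fixed}) is a fixed point theorem. A finite-index subgroup of $\SAut(F_k)$ acting on a Hadamard manifold has a fixed point as soon as \emph{most} of the subgroups supported on certain large free factors do. It is essential to allow exceptions, because these subgroups fall into many conjugacy classes, and the number of classes is not bounded in terms of $k$.

In the second stage (Section \ref{s:commuting}) we iterate this theorem. A representation with infinite image must then be infinite on a proportion $e^{-O(\sqrt n)}$ of the subgroups supported on factors of rank $k_0$. On the other hand, $F_n$ contains exponentially many factors of rank $k_0$, any two of which form a free factor together. Once transvections have been killed, the corresponding subgroups commute, and $\GL(m,\Z)$ does not have room for them.

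The third stage (Sections \ref{s:twists} and \ref{s:covers}) analyses the transvections that survive. They act on $F_m$ as twists of canonical free splittings, and the splittings associated to a basis of $F_n$ fit together into copies of its Cayley tree. Finally, as in \cite{BB}, we propagate from each basis to the Nielsen-adjacent ones (Section \ref{s:end}).

The bound on $m$ is used only in the second stage. We have not been able to remove it, and our constant $c$ is very small. Section \ref{s:beyond} says exactly what remains open.

Earlier work on maps between different ranks concerns the whole group $\Out(F_n)$ and depends on its torsion, which a finite-index subgroup need not have. Improving on Bridson and Vogtmann \cite{BV12}, Kielak \cite{Kie} showed that every homomorphism $\Out(F_n)\to\Out(F_m)$ has image of order at most $2$ when $n\ge6$ and $n\neq m<\binom n2$. For finite-index subgroups, Farb and Handel \cite{FH} classified the injective homomorphisms when $m=n\ge4$, and Hensel, Horbez and Wade \cite{HHW} extended this to the Torelli subgroup and others. The use of twist groups to detect free splittings comes from \cite{HW,HHW,BW}. Our fixed point argument is an instance of Garland's method \cite{Gar,Zuk}, in the non-linear form due to Wang \cite{Wang} and Izeki and Nayatani \cite{IN}. Its spectral input is the proof of property (T) by Kaluba, Kielak and Nowak \cite{KKN}. The removal of exceptional cells is modelled on arguments for cosystolic expansion \cite{EK}.

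\section{Background and Preliminaries}

Throughout, $F=F_n$ and $L=F_m$. We write $\ad_g(x)=gxg^{-1}$, and when $L$ is non-abelian we identify it with its group of inner automorphisms.

\subsection{Germs}
Let $A$ be a finitely generated free group. A \emph{germ} $f:A\germ H$ is a homomorphism from a finite-index subgroup of $A$ to a group $H$, two such being identified if they agree on a subgroup of finite index. Statements about $f(w)$ are understood to hold for all $w$ in some subgroup of finite index. Homomorphisms to $L$ that define the same germ agree wherever both are defined. A germ $A\germ L$ is \emph{non-abelian} if its image is.

A word $W=f_1^{n_1}\cdots f_r^{n_r}$ in non-abelian germs defines a function $W(w)=f_1(w)^{n_1}\cdots f_r(w)^{n_r}$. The following lemma says that the function determines the reduced word.

\begin{lemma}\label{l:words}
If $W$ is a non-empty reduced word in non-abelian germs $A\germ L$, then every finite-index subgroup of $A$ contains an element $w$ with $W(w)\ne1$.
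\end{lemma}

\begin{proof}
We may assume $r\ge2$, $n_i\neq0$ and $f_i\ne f_{i+1}$. Embed $L$ in $\PSL(2,\C)$, and let $\mathbf G$ be the identity component of the Zariski closure of the image of $(f_1,\dots,f_r)$. It maps onto each factor. By Goursat's lemma, its projection to the factors $i,i+1$ is either onto or is the graph of an inner automorphism $\theta$, and $\theta\ne1$ since $f_i\neq f_{i+1}$. If $\theta(g)$ commuted with $g$ for all $g$, then generically $\theta(g)=g^{\pm1}$, forcing $\theta=1$. So in both cases $[g_i,g_{i+1}]\neq1$ on a non-empty open subset of $\mathbf G$. As $\mathbf G$ is irreducible, we can choose $w$ with $[f_i(w),f_{i+1}(w)]\ne1$ for all $i$. Then $W(w^j)\ne1$ for large $j$, by Baumslag's lemma on big powers \cite{Bau}.
\end{proof}

\subsection{Transvections}
Let $B$ be a basis of $F$, let $J\subset B$ and let $e\in B^{\pm}=B\cup B^{-1}$. We say that $J$ \emph{avoids} $e$ if $e^{\pm1}\notin J$. In that case, for $w\in\<J\>$, let $\tau_e(w)$ be the automorphism that sends $e$ to $w^{-1}e$ and fixes the other letters. Then $\tau_e:\<J\>\to\Aut(F)$ is a homomorphism, and
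\begin{equation}\label{e:power}
\tau_e(w)(e^N)=\Big(\prod_{i=0}^{N-1}e^iw^{-1}e^{-i}\Big)e^N .
\end{equation}
If $e\ne e'$ and $J$ avoids both, then $\tau_e\<J\>$ commutes with $\tau_{e'}\<J\>$. We regard $\Aut\<J\>$ as a subgroup of $\Aut(F)$ fixing the letters outside $J$, so that $\alpha\tau_e(w)\alpha^{-1}=\tau_e(\alpha(w))$ for $\alpha\in\Aut\<J\>$.

\subsection{Free splittings and twists}\label{s:2.3}
Suppose $m\ge2$. A \emph{free splitting} is a minimal action of $L$, with trivial edge stabilizers, on a simplicial tree $T$ that is not a point. The \emph{natural} edges are those obtained by erasing vertices of valence $2$; they form at most $3m-3$ orbits. A non-trivial subgroup of $L$ fixes at most one point of $T$. An automorphism of $L$ that preserves $T$ is realised by a unique isometry, so we may speak of its action on $T$. Free splittings are \emph{compatible} if they have a common refinement. A finite, pairwise compatible family has a common refinement whose natural edges are those of its members \cite[Appendix A]{GL}.

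We recall the twists of $T$ (see \cite{CL,Lev05}). For each oriented edge $\e$, let $z_\e$ be an element of $L$ fixing the origin of $\e$, with $z_{g\e}=gz_\e g^{-1}$. If $\e_1\cdots\e_l$ is an edge path from $v$ to $v'$, put
\[
W(v,v')=\prod_{i=1}^l z_{\e_i}^{-1}z_{\bar\e_i},\qquad s_v(g)=W(v,gv)\,g .
\]
Then $s_v\in\Aut(L)$ and $s_v=W(v,v')s_{v'}$. The common outer class of the $s_v$ is the \emph{twist} by $z=(z_\e)$. The map $z\mapsto s_v$ is a homomorphism. The automorphism $s_v$ acts on vertices by $x\mapsto W(v,x)x$. Thus it fixes $v$, it is the identity on the stabilizer $L_v$, and it sends each edge $\e$ issuing from $v$ to $z_\e^{-1}\e$. If $T'$ refines $T$ and each $z_\e$ fixes the origin of $\e$ in $T'$, then the same outer automorphism is a twist of $T'$, with $z_\e=1$ on the new edges.

\subsection{Property (T)}
For $k\ge5$, the group $\Aut(F_k)$ has property (T) \cite{KNO,KKN}. So its finite-index subgroups have finite abelianization and fix a point whenever they act on a tree. We also need the quantitative form proved in \cite[\S5]{KKN}: there is a constant $\kappa>0$ such that, for $k\ge9$, every vector $\xi$ in an orthogonal representation of $\SAut(F_k)$ without non-zero invariant vectors satisfies
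\begin{equation}\label{e:gap}
\E_s\|s\xi-\xi\|^2\ \ge\ \frac{\kappa}{k}\,\|\xi\|^2 .
\end{equation}
Here $s$ runs over the $4k(k-1)$ Nielsen transformations, and $\E$ denotes the average.

The first part of the next lemma is dual to a theorem of Farb and Hensel \cite{FHe}.

\begin{lemma}\label{l:noinv}
Let $A$ be free of rank at least $5$.
\begin{enumerate}
\item A germ $\chi:A\germ\R$ that is invariant under a finite-index subgroup of $\Aut(A)$ is zero.
\item If a finite-index subgroup $K<A$ acts on a simplicial tree, and the translation length function is invariant under a finite-index subgroup of $\Aut(A)$, then $K$ fixes a point.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the domain $K$ is characteristic.

(1) Let $\D$ be the group of automorphisms that fix $\chi$ and act trivially on $A/K$. For $g\in A$, the map $\alpha\mapsto\chi(\alpha(g)g^{-1})$ is a homomorphism $\D\to\R$, so it vanishes. Taking $\alpha=\ad_u$ with $u\in K$ gives $\chi(u)=\chi(gug^{-1})$. Hence $\chi$ extends to $A$, and $\mathrm{Hom}(A,\R)$ has no non-zero vector with finite orbit.

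(2) Suppose that $K$ has no fixed point. If the action is irreducible, its length function determines the minimal subtree \cite{CM}. So a finite-index subgroup of $\Aut(A)$ acts on this subtree, with $\ad_u$ acting as $u$, contrary to property (T). Otherwise the length function is $|\chi|$ on a subgroup of index at most $2$, for some homomorphism $\chi\ne0$, contrary to (1).
\end{proof}

\section{Fixed points pass from most free factors to the whole group}\label{s:fixed}

Put $\lambda=10^{-4}$. Fix a basis of $F_k$ and $r$ disjoint non-empty subsets of it, all of the same size, which we call \emph{blocks}. Throughout this section we assume that
\begin{equation}\label{e:adm}
r\ge1000\qquad\text{and}\qquad16k\le\lambda\kappa(r-1)^2 .
\end{equation}
Let $G=\SAut(F_k)$. Let $G_i$ be the copy of $\SAut$ supported on the letters outside the $i$th block, and $G_{ij}$ the copy supported outside the $i$th and $j$th blocks.

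Let $\D<G$ be a subgroup of finite index acting by isometries on a Hadamard manifold $M$. A \emph{vertex} is a pair $(i,\D gG_i)$. It is \emph{active} if $\D\cap gG_ig^{-1}$ has no fixed point in $M$. Choosing $\D g\in\D\backslash G$ and $i$ uniformly at random defines a probability measure $\mu$ on the vertices.

\begin{theorem}\label{t:fixed}
If the set of active vertices has measure at most $10^{-3}$, then $\D$ has a fixed point in $M$.
\end{theorem}

\subsection{Expansion}

\begin{lemma}\label{l:exp}
Let $\xi_1,\dots,\xi_r$ be vectors in an orthogonal representation of $G$, with $\xi_i$ fixed by $G_i$. Let $\xi=\E_i\xi_i$ and let $\bar\xi$ be its projection to the invariant vectors. Then
\[
\|\xi\|^2\le\|\bar\xi\|^2+\lambda\,\E_i\|\xi_i\|^2 .
\]
The same holds for representations of $G_i$ and vectors $\xi_j$ $(j\neq i)$ fixed by $G_{ij}$.
\end{lemma}

\begin{proof}
We may assume that there are no invariant vectors. A Nielsen transformation $s$ involves two letters, and fixes $\xi_i$ unless one of them lies in the $i$th block. So $\|s\xi-\xi\|^2\le8r^{-2}\sum\|\xi_i\|^2$, the sum being over the blocks that $s$ meets. Each block is met with probability at most $2/r$, whence $\E_s\|s\xi-\xi\|^2\le16r^{-2}\,\E_i\|\xi_i\|^2$. Now apply \eqref{e:gap} and \eqref{e:adm}. For $G_i$ the argument is the same, with $r-1$ blocks.
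\end{proof}

An \emph{edge} is a pair $(\{i,j\},\D gG_{ij})$ with $i\ne j$. Its ends are $(i,\D gG_i)$ and $(j,\D gG_j)$. Thus each $\omega\in\D\backslash G$ determines $r$ vertices $\omega_i$ and edges $\omega_{ij}$ between them. We also write $\mu$ for the distribution of $\omega_{ij}$, and $\mu_v$ for this distribution conditioned on $\omega_i=v$.

Apply Lemma \ref{l:exp} to indicator functions on $\D\backslash G$ and on its $G_i$-orbits. For a set $V$ of vertices, and $i\neq j$ chosen at random, we obtain
\begin{equation}\label{e:mix1}
\mathrm{Prob}(\omega_i\in V,\ \omega_j\in V)\le2\mu(V)^2+2\lambda\mu(V).
\end{equation}
For sets $P,Q$ of edges at $v$, and $j,l\ne i$ chosen independently, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:mix2}
\mathrm{Prob}(\omega_{ij}\in P,\ \omega_{il}\in Q\mid\omega_i=v)\le\mu_v(P)\mu_v(Q)+\lambda\sqrt{\mu_v(P)\mu_v(Q)} .
\end{equation}

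\subsection{Discarding the exceptions}
A \emph{random triangle} on an edge $\e$ of type $\{i,j\}$ is obtained by choosing $\omega$ with $\omega_{ij}=\e$ and an index $l\neq i,j$. Its other sides are $\omega_{il}$ and $\omega_{jl}$.

\begin{lemma}\label{l:prune}
Under the hypothesis of Theorem \ref{t:fixed}, there is a set of \emph{good} edges, of measure at least $0.99$, such that
\begin{enumerate}
\item no good edge has an active end;
\item with probability at least $0.9$, a random triangle on a given good edge has all of its sides good.
\end{enumerate}
\end{lemma}

\begin{proof}
We build a set $V$ of vertices and a set $E$ of edges, calling an edge \emph{bad} if it lies in $E$ or has an end in $V$. Initially $V$ is the set $V_0$ of active vertices and $E$ is empty. Apply the following rules one step at a time, using (b) only when (a) is unavailable.
\begin{enumerate}
\item[(a)] If $v\notin V$ and the bad edges at $v$ have $\mu_v$-measure more than $1/50$, add $v$ to $V$.
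\item[(b)] If $\e$ is not bad, but a random triangle on $\e$ has a bad side with probability more than $1/10$, add $\e$ to $E$.
\end{enumerate}
The process stops, and the edges that are not bad then satisfy (1) and (2). We must bound $\mu(V)$ and $\mu(E)$. The following estimates hold after every step.

When (b) is applied to $\e$, one of its ends $v$ has the property that the other side at $v$ of a random triangle is bad with probability more than $1/20$. We charge $\e$ to $v$. Let $E_v$ be the set of edges charged to $v$, and let $Z_v$ be the set of bad edges at $v$ just before the latest charge to $v$. Then $\mu_v(Z_v)\le1/50$. Since $\frac1{20}\cdot\frac{r-2}{r-1}\ge\frac1{25}$, inequality \eqref{e:mix2} gives
\[
\tfrac1{25}\mu_v(E_v)\le\tfrac1{50}\mu_v(E_v)+\lambda\sqrt{\mu_v(E_v)\mu_v(Z_v)},
\]
so $\mu_v(E_v)\le(50\lambda)^2\mu_v(Z_v)$. Each edge of $Z_v$ lies in $E$ or has its other end in $V$. Averaging over $v$, we get $\mu(E)\le2(50\lambda)^2(\mu(E)+\mu(V))$. Hence $\mu(E)\le10^{-4}\mu(V)$.

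At each $v\in V\smallsetminus V_0$, more than $1/50$ of the edges lie in $E$ or have their other end in $V$. By \eqref{e:mix1},
\[
\tfrac1{50}\big(\mu(V)-\mu(V_0)\big)\le\mu(E)+2\mu(V)^2+2\lambda\mu(V).
\]
If $\mu(V)\le4\cdot10^{-3}$, the right side is at most $\mu(V)/100$, and therefore $\mu(V)\le2\mu(V_0)\le2\cdot10^{-3}$. A single vertex has measure at most $1/r\le10^{-3}$, so by induction $\mu(V)\le2\cdot10^{-3}$ throughout. The bad edges have measure at most $2\mu(V)+\mu(E)<0.01$.
\end{proof}

\subsection{Proof of Theorem \ref{t:fixed}}
Let $\mathcal K$ be the graph whose vertices are the pairs $(i,gG_i)$ that lie over ends of good edges, and whose edges are the pairs $(\{i,j\},gG_{ij})$ that lie over good edges. The $\D$-equivariant maps $y$ from the vertex set of $\mathcal K$ to $M$ form a finite product of non-empty, closed, totally geodesic submanifolds of $M$. Weighting the factors by $\mu$ makes this a complete Riemannian manifold $\mathcal Y$. Write $y_i(g)=y(i,gG_i)$, and define
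\[
\xi_{ij}(g)=\exp_{y_i(g)}^{-1}y_j(g)
\]
if $(\{i,j\},gG_{ij})$ lies over a good edge, and $\xi_{ij}(g)=0$ otherwise. The \emph{energy} $\En(y)=\E|\xi_{ij}|^2$ is a smooth function on $\mathcal Y$. Here and below we average over $\D g$ and over distinct indices.

We first bound $\E\<\xi_{ij},\xi_{il}\>$ from below. If all three sides of the triangle are good, non-positive curvature gives
\[
2\<\xi_{ij},\xi_{il}\>\ge|\xi_{ij}|^2+|\xi_{il}|^2-|\xi_{jl}|^2 .
\]
By symmetry in $i,j,l$ and Lemma \ref{l:prune}(2), such triangles contribute at least $0.45\,\En$. For the others we use $2\<\xi_{ij},\xi_{il}\>\ge-|\xi_{ij}|^2-|\xi_{il}|^2$; they contribute at least $-0.1\,\En$. Writing $\xi_i=\E_{j\neq i}\,\xi_{ij}$, we conclude that
\begin{equation}\label{e:lower}
\E|\xi_i|^2\ge0.35\,\En .
\end{equation}

Now fix a vertex $v=(i,gG_i)$ of $\mathcal K$, with stabilizer $\D_v$. The $\D_v$-equivariant functions $gG_i\to T_{y(v)}M$ form an orthogonal representation of $G_i$, acting by right translation, in which $\xi_{ij}$ is fixed by $G_{ij}$. The invariant vectors are the constant functions with value tangent to the fixed set of $\D_v$. By the first variation formula, the projection of $\xi_i$ to them is the component at $v$ of $-\frac14\nabla\En$. So Lemma \ref{l:exp} gives
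\[
\E|\xi_i|^2\le\tfrac1{16}\|\nabla\En\|^2+\lambda\En .
\]
With \eqref{e:lower}, this shows that $\|\nabla\En\|^2\ge4\En$ everywhere on $\mathcal Y$. Along the downward gradient flow, therefore, $\En$ decays exponentially and $\sqrt\En$ decreases at least as fast as arc length increases. So the flow converges to a map $y$ with $\En(y)=0$. This map is constant on each component of $\mathcal K$.

It remains to find a component with finite $\D$-orbit, for then $\D$ has a finite orbit in $M$ and fixes its circumcentre. Suppose that there is none. Then $\ell^2(\pi_0\mathcal K)$ has no $\D$-invariant vectors, so the induced representation of $G$ has no invariant vectors. Let $\zeta_i(g)$ be the unit mass at the component containing $(i,gG_i)$, or zero if this is not a vertex of $\mathcal K$. Then $\zeta_i$ is a $G_i$-fixed vector of norm at most $1$ in the induced representation. Since the good edges have measure at least $0.99$, we have $\|\E_i\zeta_i\|^2\ge0.99(r-1)/r$. This contradicts Lemma \ref{l:exp}.\qed

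\section{Commuting factors: the proof of Theorem \ref{thm3}}\label{s:commuting}

Let $\G<\Aut(F)$ be a subgroup of finite index, which we may assume is normal, and let $\eta:\G\to\GL(m,\Z)$ have infinite image. Fix a basis $B$, and for $S\subset B$ put $G_S=\SAut\<S\>$. Say that a coset $\G g$ is \emph{$S$-active} if $\eta(\G\cap gG_Sg^{-1})$ is infinite. The proportion of $S$-active cosets depends only on $k=|S|$, and we denote it by $p(k)$. It is a non-decreasing function of $k$, and $p(n)=1$.

\subsection{Many small factors are active}

\begin{proposition}\label{p:density}
There are absolute constants $k_0\ge9$ and $C$ such that $p(k_0)\ge2^{-C\sqrt n}$ whenever $n\geq k_0$.
\end{proposition}

\begin{proof}
Choose $C_1$ and then $k_0$ so that, for all $k\ge k_0$, the integer $r=\lceil C_1\sqrt k\rceil$ satisfies \eqref{e:adm} and $b=\lfloor k/r\rfloor$ is at least $\sqrt k/4C_1$. Let $|S|=k\ge k_0$, and choose $r$ blocks of size $b$ in $S$.

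The positive definite forms on $\R^m$ make up a Hadamard manifold, in which a subgroup of $\GL(m,\Z)$ has a fixed point if and only if it is finite. If $\G g$ is $S$-active, we may therefore apply Theorem \ref{t:fixed} to $\D=g^{-1}\G g\cap G_S$ and conclude that its active vertices have measure more than $10^{-3}$. The set $\D\backslash G_S$ is the $G_S$-orbit of $\G g$. Averaging over the $S$-active orbits gives
\[
p(k-b)\ge10^{-3}p(k).
\]
Passing from $k$ to $k-b$ reduces $\sqrt k$ by at least $1/8C_1$. So, starting from $n$, we reach a rank less than $k_0$ in at most $8C_1\sqrt n$ steps.
\end{proof}

Note that this proposition makes no assumption about $m$ or about transvections.

\subsection{Many small factors commute}
Assume now that $\eta$ kills a finite-index subgroup of each transvection group of rank $k=k_0$. Let $S=\{a_1,\dots,a_k\}\subset B$. As $\G$ has finite index, there is a characteristic subgroup $K<\<S\>$ of finite index such that $\ker\eta$ contains the normal closure $N$, in $\Aut(F)$, of the groups $\tau_e(K)$ with $e\in B^\pm\smallsetminus S^\pm$.

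Let $G^0<G_S$ be the finite-index subgroup acting trivially on $\<S\>/K$. Let $Z$ be generated by $\Aut\<B\smallsetminus S\>$ and the groups $\tau_e\<S\>$. Since $\alpha\tau_e(w)\alpha^{-1}=\tau_e(\alpha(w))$, the groups $G^0$ and $Z$ commute modulo $N$.

\begin{lemma}\label{l:commute}
Let $\{v_1,\dots,v_k\}$ be part of a basis of $\<B\smallsetminus S\>$. Let $\theta$ send each $a_j$ to $a_jv_j$ and fix $B\smallsetminus S$. Then $G^0$ and $\theta G^0\theta^{-1}$ commute modulo $N$.
\end{lemma}

\begin{proof}
After conjugating by an element of $\Aut\<B\smallsetminus S\>$, we may assume that the $v_j$ belong to $B$. Let $z,z'\in Z$ be given by $z(v_j)=a_jv_j^{-1}$ and $z'(v_j)=a_jv_j$, and let $\pi$ interchange each $a_j$ with $v_j$; all other letters are fixed. Both $\theta z$ and $z'\pi$ send $a_j\mapsto a_jv_j$ and $v_j\mapsto a_j$, so they are equal. Modulo $N$, therefore,
\[
\theta G^0\theta^{-1}=z'(\pi G^0\pi^{-1})z'^{-1}\qquad\text{and}\qquad G^0=z'G^0z'^{-1}.
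\]
The groups $G^0$ and $\pi G^0\pi^{-1}$ are supported on disjoint sets of letters, so they commute.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{thm3}.}
Put $t=\lfloor n/k\rfloor-1$, and choose distinct letters $d_{jl}\in B\smallsetminus S$ for $1\le j\le k$ and $1\le l\le t$. For $I\subset\{1,\dots,t\}$, let $u_j^I$ be the product of the $d_{jl}$ with $l\in I$, in increasing order. Let $\theta_I$ send each $a_j$ to $a_ju_j^I$ and fix the other letters.

If $I\ne I'$, then $\theta_I^{-1}\theta_{I'}$ sends $a_j$ to $a_jv_j$, where $v_j=(u_j^I)^{-1}u_j^{I'}$. The word $v_j$ involves only the letters $d_{j1},\dots,d_{jt}$, and one of them occurs exactly once. So Lemma \ref{l:commute} applies, and the $2^t$ groups $\theta_IG^0\theta_I^{-1}$ commute pairwise modulo $N$.

By averaging, there is an element $g$ such that $\G g\theta_I$ is $S$-active for at least $p(k)2^t$ sets $I$. For these $I$, the groups
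\[
H_I=\eta\big(\G\cap g\theta_IG^0\theta_I^{-1}g^{-1}\big)
\]
are infinite and commute pairwise. They have property (T), so they are not virtually solvable. Hence the Lie algebra of the Zariski closure of each contains a copy of $\mathfrak{sl}_2(\C)$. These copies commute, so their sum is direct, and its rank is at most $m$. Thus
\[
m\ \ge\ p(k_0)\,2^t\ \ge\ 2^{\,n/k_0-2-C\sqrt n}.
\]
This exceeds $2^{cn}$ if $c=1/2k_0$ and $n\ge n_0$, where $n_0$ is sufficiently large. We also arrange that $n_0\ge k_0+4$.\qed

\section{Transvections act by twists}\label{s:twists}

In this section and the next, $n\ge10$ and $m$ is arbitrary. We fix a subgroup $\G<\Aut(F)$ of finite index and a homomorphism $\rho:\G\to\Out(L)$.

\subsection{Polynomial growth}
We use the following facts from \cite[\S3]{BFH00}. Each $\phi\in\Out(L)$ has a finite set $\mathcal L(\phi)$ of attracting laminations. This set is unchanged on passing to a positive power, is permuted by the centralizer of $\phi$, and is empty if and only if $\phi$ grows polynomially. Its size is bounded in terms of $m$ \cite{Lev09}. The stabilizer of an attracting lamination $\Lambda$ admits a homomorphism $\PF_\Lambda$ to $\R$ such that $\PF_\Lambda(\phi)>0$ if and only if $\Lambda\in\mathcal L(\phi)$.

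The proof below rests on the relation behind the poison subgroups of Formanek and Procesi \cite{FP}.

\begin{proposition}\label{p:poly}
If $J\subset B$ avoids $e$ and $|J|=n-2$, then $\rho\tau_e(w)$ grows polynomially for all $w$ in a finite-index subgroup of $A=\<J\>$.
\end{proposition}

\begin{proof}
We may assume that $\G$ is normal. Let $e'$ be the remaining letter, and put $\sigma=\rho\tau_e$ and $\sigma'=\rho\tau_{e'}$.

Consider the attracting laminations $\Lambda$ that are preserved by $\sigma(K)$ for some finite-index $K<A$, and for which the germ $\PF_\Lambda\circ\,\sigma$ is non-zero. We claim that there are none. Given finitely many of them, we can find $u$ on which none of these germs vanishes, and then they all lie in $\mathcal L(\sigma(u))\cup\mathcal L(\sigma(u)^{-1})$. So they form a finite set, which is permuted by $\G\cap\Aut(A)$. Each of the germs is therefore invariant under a finite-index subgroup of $\Aut(A)$, contrary to Lemma \ref{l:noinv}.

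Now let $\Lambda\in\mathcal L(\sigma(w))$. After replacing $w$ by a power, $\sigma'(w)$ preserves $\Lambda$. If $\PF_\Lambda(\sigma'(w))$ were non-zero, $\Lambda$ would belong to $\mathcal L(\sigma'(w)^{\pm1})$, which is permuted by the image of $\sigma$; this contradicts the claim. So $\Lambda$ lies in $\mathcal L(\sigma(w)\sigma'(w))$ and not in $\mathcal L(\sigma'(w))$. The same holds with $\sigma$ and $\sigma'$ interchanged, and with $\rho$ replaced by $\rho\circ\ad_x$ for any $x\in\Aut(F)$. Hence the function
\[
\ell(\gamma)=\sum_{x\in\G\backslash\Aut(F)}\big|\mathcal L(\rho(x\gamma x^{-1}))\big|\qquad(\gamma\in\G)
\]
satisfies $\ell(\tau_e(w)\tau_{e'}(w))\ge\ell(\tau_e(w))+\ell(\tau_{e'}(w))$. But $\ell$ is invariant under conjugation by $\Aut(F)$, and these three automorphisms are conjugate: the product fixes $e^{-1}e'$. So $\ell(\tau_e(w))=0$.
\end{proof}

\subsection{Twisting trees}
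Let $A$ be free of rank at least $2$, and let $\sigma:A\germ\Out(L)$ be a germ. A \emph{lift} of $\sigma$ is a germ $s:A\germ\Aut(L)$ that projects to $\sigma$. A free splitting is \emph{$\sigma$-invariant} if it is preserved by $\sigma(K)$ for some finite-index $K<A$. Each edge $\e$ of such a splitting is fixed by a unique lift $s_\e$. The group
\[
\N=\{(\alpha,\Phi)\in\Aut(A)\times\Aut(L):\ \sigma\circ\alpha=[\Phi]\sigma[\Phi]^{-1}\}
\]
acts on the lifts and on the $\sigma$-invariant splittings. It also acts on germs $f:A\germ L$, by $f\mapsto\Phi f\alpha^{-1}$.

\begin{definition}
A \emph{twisting tree} is a point or a free splitting $U$ whose edges have been equivariantly oriented and labeled. We call the oriented edges \emph{arrows}. The label of an arrow $\e$ is a non-abelian germ $f_\e:A\germ L$ fixing the origin of $\e$. We require that $f_{g\e}=\ad_gf_\e$, and that distinct arrows have distinct labels.

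The tree \emph{represents} $\sigma$ if $\sigma(w)$ is the twist given by $z_\e=f_\e(w)$ and $z_{\bar\e}=1$. A point represents the trivial germ.
\end{definition}

In a twisting tree, $W(v,v')$ is a reduced word in the labels, and each $s_v$ is a lift of $\sigma$. By Lemma \ref{l:words}, distinct vertices have distinct lifts. An arrow $\e$ from $v$ to $v'$ is fixed by $s_{v'}=f_\e s_v$. The lift $s_v$ moves $\e$ while centralizing the non-abelian group $L_v$, so $\sigma$ is non-trivial unless $U$ is a point.

Suppose we have a labeled tree as in the definition, except that labels may be trivial or repeated. Collapse the arrows with trivial label. Identify arrows with equal labels; these have a common origin, so the result is again a tree, and its edge stabilizers are trivial. Then pass to the minimal subtree. This process of \emph{reduction} produces a twisting tree representing the same germ.

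\begin{lemma}\label{l:elliptic}
If $\Phi\in\Aut(L)$ preserves free splittings $T$ and $Y$ and fixes an edge $\e$ of $T$, then $\Phi$ is elliptic in $Y$.
\end{lemma}

\begin{proof}
Map a Cayley tree of $L$ equivariantly to $T$ and to $Y$. The midpoint of $\e$ has finite preimage. If the axis of $g\in L$ in $T$ contains $\e$, then its axis in the Cayley tree meets this preimage. By bounded cancellation \cite[\S2.2]{BFH05}, the axis or fixed point of $g$ in $Y$ meets a bounded set that does not depend on $g$. This applies to $\Phi^j(g)$ for all $j\in\Z$. If $\Phi$ were hyperbolic in $Y$, it would follow that $g$ has the same axis as $\Phi$. But there are non-commuting elements whose axes in $T$ contain $\e$, and these cannot share an axis in $Y$.
\end{proof}

\begin{lemma}\label{l:compat}
Let $U$ be a twisting tree representing a non-trivial germ $\sigma$, and let $Y$ be a $\sigma$-invariant free splitting. Then $U$ and $Y$ have a common refinement in which each $f_\e$ fixes the origin of $\e$. Moreover, the lift of each edge of $Y$ is $s_v$ for some vertex $v$ of $U$.
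\end{lemma}

\begin{proof}
Let $\e$ be an arrow from $v$ to $v'$. Suppose that the image of $f_\e$ is not elliptic in $Y$. Being non-abelian, it acts irreducibly. As $s_v$ commutes with it, $s_v$ fixes its minimal subtree pointwise. Then $s_{v'}(w)=f_\e(w)s_v(w)$ is hyperbolic for some $w$, contrary to Lemma \ref{l:elliptic}. So $f_\e$ fixes a unique vertex $p_\e$ of $Y$, and $s_v$ and $s_{v'}$ fix $p_\e$ as well.

Let $Y_v$ be the subtree of points fixed by $s_v(K)$ for some finite-index $K<A$. It is $L_v$-invariant, and contains $p_\e$ for every arrow $\e$ incident to $v$. Form a tree $\widehat U$ by replacing each vertex $v$ of $U$ with $Y_v$, attaching both ends of each arrow $\e$ at the copies of $p_\e$. Collapsing the arrows defines an equivariant map $\widehat U\to Y$, which is onto by minimality. An edge in $Y_v$ has lift $s_v$, so each edge of $Y$ lies in exactly one $Y_v$. Therefore the map has connected fibres, and $\widehat U$ is the required refinement.
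\end{proof}

\begin{corollary}\label{c:unique}
A twisting tree representing $\sigma$ is unique up to a unique equivariant isomorphism, and this preserves labels. In particular, $\N$ acts on it and permutes its labels.
\end{corollary}

\begin{proof}
Let $U$ and $U'$ represent $\sigma\neq1$. By Lemma \ref{l:compat}, there are vertices $v\in U$ and $v'\in U'$ with the same lift. By Lemma \ref{l:words}, the words $W(v,gv)$ and $W(v',gv')$ are then equal for all $g\in L$. The maps $x\mapsto W(v,x)$ and $x\mapsto W(v',x)$ embed $U$ and $U'$ in the Cayley tree of the free group on the non-abelian germs. By minimality, both images are the union of the segments $[1,W(v,gv)]$. This gives the isomorphism. It is unique because a free splitting has no non-trivial equivariant automorphisms.
\end{proof}

\subsection{Existence}
The first part of the next proof is a standard JSJ argument \cite{GL}; compare the canonical splittings of Guirardel and Horbez \cite{GH}.

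\begin{proposition}\label{p:exist}
Suppose that $A$ has rank at least $5$, that every $\sigma(w)$ grows polynomially, and that $\N$ projects onto a finite-index subgroup of $\Aut(A)$. Then $\sigma$ is represented by a twisting tree.
\end{proposition}

\begin{proof}
We argue by induction on the rank of $L$. If it is at most $1$, then $\sigma$ is trivial. Otherwise the set $\mathcal S$ of $\sigma$-invariant free splittings is non-empty: by the Kolchin theorem \cite[Theorem 1.1]{BFH05}, a finitely generated group of polynomially growing outer automorphisms has a finite-index subgroup that preserves a free splitting. Choose $T\in\mathcal S$ with as many orbits of natural edges as possible.

Let $E=\{(w,\Phi)\in K\times\Aut(L):[\Phi]=\sigma(w)\}$, where $K<A$ is a finite-index subgroup that we shrink whenever necessary. Then $E$ acts on $T$ with the same orbits as $L$. Its vertex stabilizers $E_v$ are finitely generated, and its edge stabilizers are the graphs of the lifts $s_\e$. We have:
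\begin{itemize}
\item[$(*)$] If $E_v$ acts on a simplicial tree in which $L_v$ has trivial edge stabilizers, and the stabilizers of the edges at $v$ are elliptic, then $E_v$ is elliptic.
\end{itemize}
Indeed, otherwise we could blow up $v$ into the minimal subtree of $E_v$ and obtain a member of $\mathcal S$ with more natural edges.

By Lemma \ref{l:elliptic}, $(*)$ applies to every $Y\in\mathcal S$, so there is an $E$-equivariant surjection $T\to Y$. It follows that every lift of an edge of $Y$ is the lift of an edge of $T$. It also follows that the non-trivial groups $L_v$ are the maximal subgroups of $L$ that are elliptic in all members of $\mathcal S$. So $\N$ permutes the lifts $s_\e$ and the groups $L_v$. If $V=L_v\neq1$, then $s_\e$ normalizes $V$ if and only if it is the lift of an edge at $v$. The pairs $(V,s)$ so obtained fall into finitely many $L$-orbits. Hence the stabilizer $\N(V,s)$ of each projects onto a finite-index subgroup of $\Aut(A)$.

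We claim that each vertex $v$ has a lift $s_v$ centralizing $L_v$, with $s_{gv}=gs_vg^{-1}$, such that for each edge $\e$ at $v$ we have $s_\e=f_\e s_v$, where the germ $f_\e:A\germ L_v$ is trivial or non-abelian.

If $L_v$ is trivial, all edges at $v$ have the same lift. If $L_v$ is cyclic, the lifts of these edges centralize $L_v$, so there are only finitely many of them. Any two differ by a germ $A\germ\Z$ that is invariant under a finite-index subgroup of $\Aut(A)$, so they are equal by Lemma \ref{l:noinv}. In both cases let $s_v$ be the common lift.

Suppose that $V=L_v$ is non-abelian. It is a proper free factor, and the germ $\sigma_V:A\germ\Out(V)$ induced by $\sigma$ satisfies our hypotheses. By induction it has a twisting tree $U_V$. If $s$ is the lift of an edge at $v$, then $\N(V,s)$ acts on $U_V$ by Corollary \ref{c:unique}, and so preserves the length function of the action of $s$. By Lemma \ref{l:noinv}, $s$ is elliptic. Now $(*)$ shows that $U_V$ is a point, so $\sigma_V$ is trivial. Let $s_v$ be the unique lift that is the identity on $V$. Then $f_\e=s_\e s_v^{-1}$ is a germ $A\germ V$ fixed by $\N(V,s_\e)$. By Lemma \ref{l:noinv} its image cannot be infinite cyclic. This proves the claim.

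Since $s_\e=s_{\bar\e}$, we have $s_v=f_\e^{-1}f_{\bar\e}\,s_{v'}$ for each edge $\e$ from $v$ to $v'$. So $s_v=W(v,gv)\,gs_vg^{-1}$, which says that $\sigma(w)$ is the twist of $T$ by $(f_\e(w))$. Subdivide each edge into two arrows pointing to its midpoint, and reduce.
\end{proof}

\section{Recognising Covers}\label{s:covers}

We fix a basis $B$ of $F$. Our goal is to assemble the twisting trees of the germs $\rho\tau_e$ into a set $\X$ with commuting actions of $L$ and $F$. This set will turn out to consist of the vertices of some Cayley trees of $F$.

\subsection{Restricting labels}
Call a germ $f:\<J\>\germ L$ \emph{equivariant} if, for every $\alpha$ in some finite-index subgroup of $\Aut\<J\>$, there is a representative $\Phi$ of $\rho(\alpha)$ with $f\alpha=\Phi f$. Restrictions to subsets of $J$ are again equivariant. So is $f\ad_g$ for $g\in\<J\>$: if $\alpha$ acts trivially modulo a small enough characteristic subgroup of finite index, then $\alpha^{-1}(g)=ug$ with $u$ in the domain of $f$, and $f\ad_g\alpha=\Phi\ad_{f(u)}f\ad_g$.

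\begin{lemma}\label{l:restrict}
Let $|J|=n-2$ and let $f:\<J\>\germ L$ be equivariant.
\begin{enumerate}
\item Either $f$ is trivial on $\<J'\>$ for every $J'\subsetneq J$, or $f$ is non-abelian on $\<a,b\>$ for all distinct $a,b\in J$. In the second case we call $f$ \emph{essential}.
\item If two essential equivariant germs agree on $\<J'\>$ for one $J'\subset J$ with $|J'|=3$, then they agree on $\<J'\>$ for every $J'\subsetneq J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\in J$ and $A=\<J\smallsetminus a\>$, and let $a^N$ lie in the domain of $f$. For $u\in A$, let $\Phi_u$ be a representative of $\rho\tau_a(u)$ with $f\tau_a(u)=\Phi_uf$. It fixes the image of $f|_A$ pointwise, and by \eqref{e:power},
\begin{equation}\label{e:W}
\Phi_u(f(a^N))=W_f(u)\,f(a^N),\qquad W_f=\prod_{i=0}^{N-1}(f\ad_{a^i}|_A)^{-1}.
\end{equation}
By Lemma \ref{l:noinv}, each factor of $W_f$ is trivial or non-abelian. All exponents are negative, so deleting the trivial factors leaves a reduced word.

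(1) If $f(a^N)=1$, then $W_f$ is empty by Lemma \ref{l:words}, so $f|_A$ is trivial. Then $f$ kills a power of every letter, and the first alternative holds. Otherwise $f$ kills no power of a letter, and $W_f$ begins with $(f|_A)^{-1}$. Suppose that $f(a^N)$ commutes with $z=f(b^N)$. Applying $\Phi_u$, we see that $W_f(u)$ commutes with $z$ for all $u$. By Lemma \ref{l:words}, $\ad_zf|_A=f|_A$. This is impossible, as $f|_A$ is non-abelian.

(2) Suppose that $f$ and $f'$ agree on $\<a,b,b'\>$. Then $\Phi_u$ and $\Phi'_u$ lie in the same outer class and agree on a non-abelian subgroup, so they are equal. By \eqref{e:W} we have $W_f=W_{f'}$, and comparing first letters shows that $f=f'$ on $\<J\smallsetminus a\>$. We may now repeat the argument with any other letter in place of $a$.
\end{proof}

\begin{proposition}\label{p:Ue}
For each $e\in B^\pm$ there is a tree $U(e)$ that is the twisting tree of $\rho\tau_e|_{\<J\>}$ for every $J$ avoiding $e$ with $3\le|J|\le n-3$. The labels of each arrow are compatible under restriction. If $\hat J\supset J$ avoids $e$ and $|\hat J|=n-2$, then each label on $\<J\>$ is the restriction of an essential equivariant germ on $\<\hat J\>$.
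\end{proposition}

\begin{proof}
Propositions \ref{p:poly} and \ref{p:exist} provide a twisting tree for $\rho\tau_e$ on $\<\hat J\>$. It has finitely many orbits of arrows, so its labels are equivariant by Corollary \ref{c:unique}. Restrict them to $\<J\>$ and reduce. By Lemma \ref{l:restrict}, the resulting tree is the same for all $J\subsetneq\hat J$ with $|J|\ge3$. Any two choices of $\hat J$ share at least three letters, so Corollary \ref{c:unique} identifies the trees that they produce, together with their labels.
\end{proof}

If $e\ne e'$ and $J$ avoids both, then $\tau_e\<J\>$ commutes with $\tau_{e'}\<J\>$, and hence preserves $U(e')$. So Lemma \ref{l:compat} applies to $U(e)$ and $U(e')$.

\subsection{Matching the arrows}
Call $J\subset B$ \emph{small} if $3\le|J|\le n-4$. Fix $N\ge2$ such that the $N$th power of each letter lies in all of the finite-index subgroups that arise below. Up to the action of $L$, only finitely many germs are involved.

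\begin{lemma}\label{l:transport}
Let $e,b\in B^\pm$ with $b\ne e^{\pm1}$, and let $J$ be small and avoid both. Let $f$ be a label of $U(e)$ on $\<J,b\>$. Then $f|_{\<J\>}$ fixes a vertex $v$ of $U(b)$, and the geodesic from $v$ to $f(b^N)v$ consists of $N$ arrows, all pointing forwards, with labels $f\ad_{b^i}|_{\<J\>}$ for $i=0,\dots,N-1$.
\end{lemma}

\begin{proof}
The vertex $v$ exists by Lemma \ref{l:compat}. For $u\in\<J\>$, the lift $s_v(u)$ and the automorphism $\Phi_u$ with $f\tau_b(u)=\Phi_uf$ both represent $\rho\tau_b(u)$. Both fix the non-abelian image of $f|_{\<J\>}$ pointwise, so they are equal. Evaluating them on $f(b^N)$ and using \eqref{e:power}, we get
\[
W(v,f(b^N)v)=\prod_{i=0}^{N-1}(f\ad_{b^i}|_{\<J\>})^{-1}
\]
as functions. The germs on the right are non-abelian by Lemma \ref{l:restrict}, since $f\ad_{b^i}$ does not kill $b^N$. So the two sides are equal as words.
\end{proof}

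Taking $i=0$, we see that the set of labels of $U(e)$ on $\<J\>$ is the same for all $e$ avoided by $J$. (To compare $e$ with $e^{-1}$, use a third letter.) Matching labels gives an $L$-equivariant bijection between the arrows of $U(e)$ and those of $U(e')$. It does not depend on $J$, because the small sets avoiding $e$ and $e'$ are connected under inclusion. These bijections are consistent, because any three letters are avoided by a common small set.

We therefore have a single set $\X$, on which $L$ acts freely with finitely many orbits. Each $x\in\X$ has an arrow $\e(x,e)$ in every $U(e)$, and a label $f_x^J$ for every small $J$. For each $J$, the label $f_x^J$ determines $x$. The element $f_x(b^N):=f_x^J(b^N)$ is non-trivial and does not depend on the choice of $J$ containing the letter of $b$.

Define $xb$ by declaring that $\e(xb,b)$ is the second arrow on the geodesic in $U(b)$ from the origin $v$ of $\e(x,b)$ to $f_x(b^N)v$. Let $J$ be small, with $|J|\ge4$, and containing the letter of $b$. By Lemma \ref{l:transport}, the germs $f^J_{xb}$ and $f_x^J\ad_b$ agree on the subgroup generated by three other letters of $J$. By Lemma \ref{l:restrict}(2), they are equal. Hence $(xb)b^{-1}=x$, and we obtain a right action of $F$ on $\X$ that commutes with the action of $L$. It satisfies
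\begin{equation}\label{e:action}
f^J_{xw}=f^J_x\ad_w\qquad\text{for all }w\in\<J\>.
\end{equation}
If $w$ lies in the domain of $f_x^J$, then $f_x^J\ad_w=\ad_{f_x^J(w)}f_x^J$, so
\begin{equation}\label{e:twistor}
f_x^J(w)\,x=xw .
\end{equation}

\subsection{Assembling the Cayley trees}
Assume for now that $\X\ne\emptyset$. Erase the vertices of valence $2$ from each $U(e)$. The origin of an arrow has non-trivial stabilizer, so it survives, and $\e(x,e)$ determines an oriented natural edge issuing from it. The $U(e)$ are pairwise compatible. Let $X$ be their common refinement, with no vertices of valence $2$ and no additional edges. We regard $\e(x,e)$ as an oriented edge of $X$. Every edge of $X$, with at least one of its orientations, is of this form.

For $a\in B$, let $X_a$ be obtained from $X$ by keeping the edges of the trees $U(e)$ with $e\ne a^{\pm1}$ and collapsing the rest. For $e\neq a^{\pm1}$,
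\begin{equation}\label{e:fix}
f_x(a^N)\text{ fixes the origin of }\e(x,e)\text{ in }X_a .
\end{equation}
Indeed, for each $e'\neq a^{\pm1},e$, Lemma \ref{l:compat} shows that it fixes the origin in the common refinement of $U(e)$ and $U(e')$. Any two vertices of $X_a$ are distinguished in one of these trees.

\begin{lemma}\label{l:star}
The oriented edges $\e(x,e)$ of $X$ are all distinct. For fixed $x$, they have a common origin $o(x)$.
\end{lemma}

\begin{proof}
Suppose that $\e=\e(x,e)=\e(x',e')$ with $e\ne e'$, and let $J$ be small and avoid both. Then $\rho\tau_e(w)$ and $\rho\tau_{e'}(w')$ are commuting twists of the common refinement of $U(e)$ and $U(e')$. Their lifts at the origin of $\e$ centralize a non-abelian group, so these commute too. Applying them to $\e$ shows that $f^J_x(w)$ commutes with $f^J_{x'}(w')$ for all $w,w'$. This cannot happen for non-abelian subgroups of a free group.

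Since $f_x(a^N)$ fixes only one vertex of $X_a$, it follows from \eqref{e:fix} that the origins of $\e(x,e)$ and $\e(x,e')$ coincide in $X_a$, for every letter $a$ other than those of $e$ and $e'$. Every edge of $X$ survives in all but at most one $X_a$, so the origins coincide in $X$.
\end{proof}

\begin{lemma}\label{l:axis}
For $a\in B$, the element $z=f_x(a^N)$ is hyperbolic in $X$. The only $\e(y,e)$ on its axis are the edges $\e(xa^i,a)$, which point forwards, and the edges $\e(xa^i,a^{-1})$, which point backwards $(i\in\Z)$. The segment from $o(x)$ to $o(xa)$ consists of one or two edges.
\end{lemma}

\begin{proof}
By \eqref{e:twistor}, $zx=xa^N$. So, by Lemma \ref{l:transport} and \eqref{e:action}, the axis of $z$ in $U(a)$ consists of the arrows $\e(xa^i,a)$, in order. Similarly, the axis of $z^{-1}$ in $U(a^{-1})$ consists of the arrows $\e(xa^{-i},a^{-1})$. By \eqref{e:fix}, $z$ is elliptic in every other $U(e)$. This proves the first two assertions. The segment from $o(x)$ to $o(xa)$ begins with $\e(x,a)$ and ends with the reverse of $\e(xa,a^{-1})$. It has no other edges, since they would be of the form $\e(y,e)$.
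\end{proof}

\begin{proposition}\label{p:factors}
The action of $F$ on $\X$ is free. Let $x_1,\dots,x_q$ represent the $(L\times F)$-orbits, and let $K_i<L$ be the stabilizer of $x_iF$. Then the rule $gx_i=x_i\iota_i(g)$ defines an isomorphism $\iota_i$ from $K_i$ to a finite-index subgroup of $F$, and $L=K_1*\dots*K_q*D$ for some $D$.
\end{proposition}

\begin{proof}
Map the Cayley tree of $F$ to $X$ by sending each vertex $w$ to $o(xw)$ and each edge to the corresponding segment. By Lemmas \ref{l:star} and \ref{l:axis}, this map is locally injective, so it is injective. Hence $F$ acts freely on $\X$. As $L$ acts freely with finitely many orbits, $\iota_i$ is as claimed.

Let $X(x)$ be the image of this Cayley tree. By Lemma \ref{l:axis}, it contains $\e(y,e)$ if and only if $y\in xF$. So the subtrees $X(x)$, one for each $F$-orbit, cover $X$ and have no edges in common. The stabilizer of $X(x_i)$ is $K_i$, and $K_i$ acts freely on it. Join each of these subtrees to each of its vertices. The resulting bipartite graph is an $L$-tree with trivial edge stabilizers, in which the $K_i$ stabilize vertices in distinct orbits. This gives the decomposition.
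\end{proof}

For $\Out(F)$ there is one more relation, and it leaves no room for a second factor.

\begin{proposition}\label{p:out}
Suppose that $\G$ contains the inner automorphisms and that $\rho$ kills them. If $\X\ne\emptyset$, then $q=1$ and $L=K_1$.
\end{proposition}

\begin{proof}
Fix $x\in\X$ and $a\in B$. The product of the $\tau_e(a^N)$, over all $e\ne a^{\pm1}$, is $\ad_{a^{-N}}$. By \eqref{e:fix}, its image under $\rho$ is a twist of $X_a$. Here $z_\e=f_y(a^N)$ if $\e=\e(y,e)$ with $e\ne a^{\pm1}$, and $z_\e=1$ otherwise.

This twist is trivial. So, at the image $v$ of $o(x)$, the lift $s_v$ is an element $h$ of $L$. Then $h$ centralizes $L_v$, and $h=z_\e^{-1}$ for every edge $\e$ issuing from $v$. In particular $h=f_x(a^N)^{-1}\neq1$. Hence $L_v$ is cyclic, and every edge of $X_a$ issuing from $v$ is of the form $\e(y,e)$.

Let $C\subset X$ be the preimage of $v$, and let $\ell\subset C$ be the axis of $f_x(a^N)$. If $o(y)\in C$, then $f_y(a^N)\in L_v$ has axis $\ell$, so $y\in x\<a\>$ by Lemma \ref{l:axis}. Every edge of $C$ is some $\e(y,a^{\pm1})$ with $o(y)\in C$, so $C=\ell$. The vertices of $\ell$ have trivial stabilizer, since $L_v$ acts freely on $\ell$. So each has valence at least $3$, and is the origin of an edge $\e(y,e)$ that leaves $C$. Thus the vertices of $\ell$ are exactly the $o(xa^i)$, and the edges issuing from $o(x)$ are exactly the $\e(x,e)$.

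As $x$ and $a$ were arbitrary, the subtree $X(x)$ contains every edge of $X$ at each of its vertices. So $X=X(x)$.
\end{proof}

\section{Propagation: the proofs of Theorems \ref{thm1} and \ref{thm2}}\label{s:end}

\subsection{Changing the basis}
We write $\X_B$ for the set constructed from the basis $B$.

\begin{lemma}\label{l:basis}
Up to isomorphism, the $(L\times F)$-set $\X_B$ does not depend on $B$.
\end{lemma}

\begin{proof}
It depends only on $B^\pm$. So, by Nielsen's theorem, it is enough to compare $B=\{a_1,\dots,a_n\}$ with $B'=\{a_1a_2,a_2,\dots,a_n\}$. Let $J_0=\{a_3,a_4,a_5\}$. Let $J$ be one of the sets $J_0$, $J_0\cup\{a_1,a_2\}$, or $J_0\cup\{a_j\}$ with $j\ge6$, and choose $e=a_i\notin J$ with $i\ge6$. The subgroup $\<J\>$ is generated by a small subset of either basis, and $\tau_e|_{\<J\>}$ is the same for both. By Corollary \ref{c:unique}, both bases give the same set of labels on $\<J\>$.

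We may therefore identify $\X_B$ and $\X_{B'}$ with the set of labels on $\<J_0\>$. For each $J$ above, the label $f_x^J$ is the unique one that restricts to $x$, so it is the same for both bases. By \eqref{e:action}, the two actions of $\<J\>$ agree. These subgroups generate $F$.
\end{proof}

Let $\gamma\in\G$ and let $\Phi$ represent $\rho(\gamma)$. The map $f\mapsto\Phi f\gamma^{-1}$ carries the labels for $B$ to the labels for $\gamma(B)$. Composing it with an isomorphism from Lemma \ref{l:basis}, we obtain a bijection $\theta$ of $\X$ such that
\[
\theta(gxw)=\Phi(g)\,\theta(x)\,\gamma(w)\qquad(g\in L,\ w\in F).
\]
So $\rho(\G)$ permutes the conjugacy classes of the factors $K_i$ in Proposition \ref{p:factors}.

Suppose that $\rho(\gamma)$ preserves the class of $K_i$. As the $K_j$ are pairwise non-conjugate, $\theta$ preserves the orbit of $x_i$. After changing $\Phi$ by an inner automorphism, we may assume that $\theta(x_i)=x_iw$ for some $w\in F$. Then $\Phi$ preserves $K_i$, and applying $\theta$ to the equation $gx_i=x_i\iota_i(g)$ gives
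\begin{equation}\label{e:cover}
\iota_i(\Phi(g))=w\,\gamma(\iota_i(g))\,w^{-1}\qquad(g\in K_i).
\end{equation}
This says that the outer action on $K_i$ is a covering homomorphism.

\subsection{The remaining factor}\label{s:7.2}
We now assume that $n\geq n_0$ and $m\le2^{cn}$.

\smallskip
\noindent{\bf End of the proof of Theorem \ref{thm2}.}
Take the decomposition from Proposition \ref{p:factors}, with $q=0$ if $\X$ is empty. By \eqref{e:cover}, part (1) holds on the finite-index subgroup that preserves the conjugacy class of each $K_i$.

The normal closure of the $K_i$ is invariant, so $\rho$ induces $\rho_D:\G\to\Out(D)$. Consider a transvection group $\tau_e\<J\>$ of rank $k_0$, for any basis. A finite-index subgroup of it acts on $L$ by twists of $U(e)$. By \eqref{e:twistor} and Lemma \ref{l:basis}, the twisting elements $f_x^J(w)$ are conjugate into the $K_i$. So this subgroup acts trivially on $D$. Theorem \ref{thm3} now shows that $\G$ acts on $H_1(D)$ through a finite group.

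The kernel of the action of $\Out(D)$ on $H_1(D)$ is residually torsion-free nilpotent \cite{BL}, so each of its non-trivial finitely generated subgroups maps onto $\Z$. By property (T), $\rho_D$ therefore has finite image.\qed

\smallskip
\noindent{\bf End of the proof of Theorem \ref{thm1}.}
Replace $\G$ by its preimage in $\Aut(F)$. If $\X$ were empty, then $\rho=\rho_D$ would have finite image. So $L=K_1$ by Proposition \ref{p:out}, and \eqref{e:cover} holds for every $\gamma\in\G$.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is immediate from Theorem \ref{thm1}. By property (T), a homomorphism from $\G$ to $\Aut(F_m)$ with infinite image still has infinite image in $\Out(F_m)$. So (3) follows from Theorem \ref{thm2}, because each $K_i$ has rank at least $n$. For (2), we also compose with the embedding $\Aut(F_m)\hookrightarrow\Out(F_{m+1})$. If the image were infinite, (1) would force $n-1$ to divide both $m-1$ and $m$.
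\end{proof}

\subsection{Beyond the exponential range}\label{s:beyond}
The bound on $m$ entered only through Theorem \ref{thm3}. If that theorem holds for every $m$, then so do Theorems \ref{thm1} and \ref{thm2}, with the proofs just given. We do not know whether it does.

What we have proved restricts any counterexample to Theorem \ref{thm1} with $n\geq n_0$ and $m>2^{cn}$. By Proposition \ref{p:out} and \eqref{e:cover}, it kills a finite-index subgroup of every transvection group of rank at most $n-3$. Its action on $H_1(F_m)$ is infinite, by the argument in Section \ref{s:7.2}. So, by Proposition \ref{p:density}, it is nevertheless infinite on some conjugate of $\SAut(F_{k_0})$ intersected with $\G$. The remaining question is thus whether a finite-index subgroup of $\Aut(F_n)$ has an integral representation with these two properties.

\end{document}
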